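\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vt}{\bar\vartheta}
\newcommand{\cv}{\chi_{\mathrm{v}}}

\title[The Grothendieck constant of a graph]{The Grothendieck constant of a graph\\ and the Lov\'asz theta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Grothendieck constant $K(G)$ of a graph $G$ measures the cost of representing inner products, along the edges of $G$, by integrals of products of bounded real functions. Alon, Makarychev, Makarychev and Naor proved that $K(G)=O(\log\vartheta(\overline G))$, where $\vartheta$ is the Lov\'asz theta function, and left open whether this is the right order for every graph. We show that it is not, by constructing graphs on $n$ vertices with
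\[
K(G)\le C \qquad\text{and}\qquad \vartheta(\overline G)\ge \exp\big(c(\log n)^{1/3}\big).
\]
The construction adapts Blei's scheme of cancelling the higher order terms of a Riesz product by means of new coordinates.

In the other direction, we prove that every graph satisfies
\[
K(G)\ge c\sqrt{\log \cv(G)},
\]
where $\cv$ is the vector chromatic number. The square root cannot be improved, even for edge-transitive graphs.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

\subsection{The inequality on a graph}
Let $G=(V,E)$ be a finite graph without loops and with at least one edge. Its \emph{Grothendieck constant} $K(G)$ is the least $K$ such that, for every real array $(a_{xy})_{xy\in E}$,
\begin{equation}\label{gi}
\sup\Big\{\sum_{xy\in E}a_{xy}\langle v_x,v_y\rangle:\ \|v_x\|=1\Big\}
\ \le\ K\max\Big\{\sum_{xy\in E}a_{xy}s_xs_y:\ s_x=\pm1\Big\},
\end{equation}
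where the $v_x$ range over a real Hilbert space. Thus $K(G)\ge1$ is the integrality gap of the semidefinite relaxation for quadratic forms supported by $G$.

Grothendieck's inequality \cite{Gr} says that $K(G)$ is bounded on bipartite graphs. On the complete graph with $n$ vertices it is at most $C\log n$ (e.g., \cite{CW}). Kashin and Szarek \cite{KS} showed that there it is at least $c\sqrt{\log n}$. Alon, Makarychev, Makarychev and Naor \cite{AMMN} improved this to $c\log n$, and began the study of $K(G)$ for general graphs. (See \cite{KN} and \cite{Pi} for surveys and applications.) Here and below, $c$ and $C$ are positive absolute constants.

\subsection{Integral representations along edges}
By a \emph{kernel} we mean a real function on $E$. Kernels are added and multiplied point-wise. We consider two sets of kernels,
\begin{align*}
\cQ&:=\big\{(\langle v_x,v_y\rangle)_{xy\in E}:\ \|v_x\|\le1\ \text{for all}\ x\big\},\\
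\cC&:=\big\{(\E f_xf_y)_{xy\in E}:\ \|f_x\|_{L^\infty}\le1\ \text{for all}\ x\big\},
\end{align*}
where the $f_x$ are \emph{real} random variables on a common probability space.

\begin{proposition}\label{P0}
The set $\cC$ is the convex hull of the kernels $(s_xs_y)_{xy\in E}$, $s\in\{-1,1\}^V$, and $K(G)$ is the least $K$ for which $\cQ\subset K\cC$.
\end{proposition}

\begin{proof}
Given $(f_x)$, choose signs $s_x$ that are conditionally independent with conditional means $f_x$. Then $\E s_xs_y=\E f_xf_y$ for $x\ne y$, which proves the first assertion. In the definition of $\cQ$ we may take unit vectors, after adding to the $v_x$ new and mutually orthogonal components. Hence the supremum and the maximum in \eqref{gi} are the support functions of the compact convex sets $\cQ$ and $\cC$.
\end{proof}

\subsection{The question}
Write $\omega(G)$ for the clique number, $\chi(G)$ for the chromatic number, and
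\begin{align*}
\vt(G)&:=\min\big\{k>1:\ \text{the constant kernel}\ -\tfrac1{k-1}\ \text{is in}\ \cQ\big\},\\
\cv(G)&:=\min\big\{k>1:\ \text{some}\ X\in\cQ\ \text{satisfies}\ X\le-\tfrac1{k-1}\big\}.
\end{align*}
The first number is $\vartheta(\overline G)$, the Lov\'asz theta function of the complement of $G$. The second is the \emph{vector chromatic number}. (See \cite{KMS}.) We have
\[
2\le\omega(G)\le\cv(G)\le\vt(G)\le\chi(G).
\]
The main result of \cite{AMMN} is
\begin{equation}\label{ammn}
c\log\omega(G)\ \le\ K(G)\ \le\ C\log\vt(G).
\end{equation}
It leaves the following open.

\begin{question}\label{Q}
Is $K(G)$ of the order $\log\vt(G)$ for every graph $G$? At least, does a bound on $K(G)$ imply a bound on $\vt(G)$?
\end{question}

By \eqref{ammn}, the answer is affirmative for perfect graphs. Alon and Berger \cite{AB} found the order $\log\vt(G)$ also for random graphs, where the two sides of \eqref{ammn} are far apart. They proved a similar lower bound for regular graphs whose nontrivial eigenvalues are all small in absolute value. Better constants for small $\vt$ appear in \cite{BOV}, and exact values for some classes of graphs in \cite{LV}. The recent theorem of Liehr, Taylor and Yu \cite{LTY} treats a related problem, in which the vectors are restricted rather than the graph.

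\subsection{The answer}
Both parts of Question \ref{Q} have a negative answer.

\begin{theorem}\label{TA}
For every sufficiently large $n$ there is a graph $G$ on $n$ vertices such that
\[
K(G)\le C\qquad\text{and}\qquad\vt(G)\ge\exp\big(c(\log n)^{1/3}\big).
\]
\end{theorem}

\noindent
Apart from isolated vertices, these are explicit Cayley graphs of finite Abelian groups.

A bound on $K(G)$ does, however, imply a bound on the vector chromatic number.

\begin{theorem}\label{TB}
Every graph $G$ satisfies $K(G)\ge c\sqrt{\log\cv(G)}$.
\end{theorem}

\noindent
For complete graphs this is the estimate of Kashin and Szarek. In that case the square root can be removed. In general it cannot.

\begin{theorem}\label{TC}
For every square integer $d\ge144$ there is an edge-transitive graph $G$ such that
\[
\frac{2^d}{16d}\le\cv(G)\le\vt(G)\le 2d\,2^d\qquad\text{and}\qquad K(G)\le3000\sqrt d .
\]
\end{theorem}

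\noindent
Finally, there are graphs with bounded $\cv$ and unbounded $K$ (Proposition \ref{PD}). So, for families of graphs,
\[
\vt\ \text{is bounded}\quad\Longrightarrow\quad K\ \text{is bounded}\quad\Longrightarrow\quad\cv\ \text{is bounded},
\]
and neither implication can be reversed.

\subsection{The method and its sources}
Blei \cite{Bl} constructs one bounded map $\Phi$ from the unit ball of a real Hilbert space into $L^\infty$, such that $\langle v,v'\rangle=\E\,\Phi(v)\Phi(v')$. He begins with the imaginary part of a Riesz product, which is bounded and has the correct linear term. The terms of order three and higher are errors. They are copied onto new coordinates and represented again with the opposite sign, and the step is repeated. The change of sign comes from a factor $\sqrt{-1}$, so $\Phi$ is complex-valued.

With real functions on a graph, to be able to change the sign of \emph{every} kernel in $\cQ$ at bounded cost is the same as to have a bound on $\vt(G)$. Our starting point is that Blei's scheme changes the signs only of the \emph{error terms}. We therefore put his new coordinates into the graph itself. They record the errors of a Riesz product, and the adjacency relation forces a change of sign on them. We then show, by polynomial extrapolation, that they do not help to change the sign of the constant kernel.

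Several other ideas are borrowed. The use of $\vt$ to absorb the error from truncating Gaussian variables is from \cite{AMMN}. The two-variable extrapolation in \S\ref{large} resembles the polynomial method for the collision problem \cite{AS}. In \S\ref{lower}, the separation of the linear part of a bounded function from its other parts follows the lower bound in \cite{AMMN}, and the random assignment of vectors to vertices is in the spirit of \cite{AB}.

The tools are in \S\ref{tools}. Theorems \ref{TA} and \ref{TB} are proved in \S\ref{upper} and \S\ref{lower}, and the two remaining examples are in \S\ref{var}. Numerical constants have not been optimized.

\section{\bf Tools}\label{tools}

\subsection{Reversible kernels}
We call a kernel \emph{reversible} if it belongs to
\[
\cS:=\cQ\cap(-\cQ).
\]
This set is compact, convex and symmetric. Tensor products of vectors show that $\cQ$ is closed under multiplication, and hence
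\begin{equation}\label{ideal}
X\in\cS,\ \ Y\in\cQ\quad\Longrightarrow\quad XY\in\cS.
\end{equation}
The constant kernel $1/(\vt(G)-1)$ is reversible. Therefore, by \eqref{ideal},
\begin{equation}\label{flip}
\cQ\subset\vt(G)\,\cS.
\end{equation}

\subsection{The alternating series}
On reversible kernels, Blei's iteration can be carried out with real functions. (The next lemma follows also from Krivine's method; cf.\ \cite{BOV}.)

\begin{lemma}\label{Lalt}
For every graph, $\cS\subset4\,\cC$.
\end{lemma}

\begin{proof}
For a standard Gaussian vector $g$ and unit vectors $v,v'$,
\[
\E\sin\langle g,v\rangle\sin\langle g,v'\rangle
=\tfrac12\big(e^{-\|v-v'\|^2/2}-e^{-\|v+v'\|^2/2}\big)=e^{-1}\sinh\langle v,v'\rangle .
\]
Thus $\sinh X\in e\,\cC$ for every $X\in\cQ$. Let $\delta=\sinh1-1$. Given $X_1\in\cS$, define
\[
X_{j+1}=-\delta^{-1}(\sinh X_j-X_j),\qquad j\ge1.
\]
The kernel $-X_{j+1}$ is a convex combination of $X_j^3,X_j^5,\dots$, so by \eqref{ideal} and induction every $X_j$ is reversible. Since $X_j=\sinh X_j+\delta X_{j+1}$,
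\[
X_1=\sum_{j\ge1}\delta^{j-1}\sinh X_j\ \in\ \frac e{1-\delta}\,\cC\ \subset\ 4\,\cC. \qedhere
\]
\end{proof}

\subsection{Riesz products}
For kernels $Y_1,\dots,Y_D$, put
\[
R(Y_1,\dots,Y_D):=\sum_{J\subset[D],\ |J|\ \mathrm{odd}}D^{-|J|}\prod_{j\in J}Y_j ,
\]
where $[D]=\{1,\dots,D\}$.

\begin{lemma}\label{Lriesz}
Let $D\ge125$, and suppose $\vt(G)\le e^{3D/4}$. If $Y_1,\dots,Y_D\in\cQ$, then
\[
R(Y_1,\dots,Y_D)\in3000\,\cC .
\]
\end{lemma}

\begin{proof}
Take independent centered Gaussian fields $(g_j(x))_{x\in V}$, $j\in[D]$, with unit variances, such that $g_j$ has covariance $Y_j$ on the edges. Let
\[
f_x=\operatorname{Im}\prod_{j=1}^D\Big(1+\sqrt{-1}\,\frac{g_j(x)}{\sqrt D}\Big)
=\sum_{|J|\ \mathrm{odd}}(-1)^{(|J|-1)/2}D^{-|J|/2}\prod_{j\in J}g_j(x).
\]
Terms with different $J$ are orthogonal. Hence the kernel $\E f_xf_y$ equals $R(Y_1,\dots,Y_D)$, and $\|f_x\|_{L^2}^2\le\sinh1$. Also,
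\[
f_x^2\le e^{T_x/D},\qquad\text{where}\quad T_x=\sum_jg_j(x)^2 .
\]
Let $f'_x=f_x\mathbf 1_{\{T_x\le8D\}}$. Then $|f_x'|\le e^4$, so the kernel $\E f'_xf'_y$ is in $e^8\cC$. Moreover,
\[
\|f_x-f'_x\|_{L^2}^2\le e^8\,\E\,e^{(T_x-8D)/4}=e^{8-2D}2^{D/2}\le\eta^2,
\qquad\eta:=e^{4-4D/5}.
\]
The functions
\[
h_x^\pm=\frac12\Big(\frac{f_x+f'_x}4\pm\frac{f_x-f'_x}\eta\Big)
\]
are in the unit ball of $L^2$, and
\[
f_xf_y-f'_xf'_y=4\eta\,(h_x^+h_y^+-h_x^-h_y^-).
\]
By \eqref{flip}, the expectation of the right side is a kernel in $8\eta\vt(G)\,\cS$, and $8\eta\vt(G)\le8e^{4-D/20}\le1$. By Lemma \ref{Lalt}, $R(Y_1,\dots,Y_D)\in(e^8+4)\,\cC\subset3000\,\cC$.
\end{proof}

\subsection{Cayley graphs and extrapolation}
Let $\Gamma$ be a finite Abelian group, and let $\Sigma=-\Sigma\subset\Gamma\setminus\{0\}$. In the Cayley graph of $\Sigma$, the vertices $x,y\in\Gamma$ are adjacent if $x-y\in\Sigma$. For a measure $W$ on $\Gamma$ and a character $\xi$, write $\widehat W(\xi)=\sum_\gamma W(\gamma)\xi(\gamma)$. The following is the usual eigenvalue bound.

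\begin{lemma}\label{Lcay}
Let $W$ be a symmetric real measure on $\Sigma$ with total mass $1$, such that $\widehat W\ge-\epsilon$. Then the Cayley graph $G$ of $\Sigma$ satisfies $\vt(G)\ge1+1/\epsilon$. If $W$ is nonnegative, then also $\cv(G)\ge1+1/\epsilon$.
\end{lemma}

\begin{proof}
For unit vectors $v_x$, Parseval's formula gives
\[
\frac1{|\Gamma|}\sum_{x,\gamma}W(\gamma)\langle v_x,v_{x+\gamma}\rangle=\sum_\xi\widehat W(\xi)\,\|\hat v(\xi)\|^2\ge-\epsilon .
\]
If the inner products on the edges equal $-1/(k-1)$, then so does the left side. If they are at most $-1/(k-1)$ and $W\ge0$, then so is the left side.
\end{proof}

\begin{lemma}\label{Lext}
Let $m\ge1$ be an integer and $0\le\theta\le m$. There are real numbers $\lambda_0,\dots,\lambda_m$ with $\sum_j|\lambda_j|\le8^m$, such that $p(-\theta)=\sum_j\lambda_j\,p(j)$ for every polynomial $p$ of degree at most $m$.
\end{lemma}

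\begin{proof}
Expand the differences in Newton's formula $p(-\theta)=\sum_{k=0}^m\binom{-\theta}k\Delta^kp(0)$. The absolute values of the coefficients add up to at most
\[
\sum_{k=0}^m2^k\binom{m+k-1}k\le2^m\binom{2m}m\le8^m. \qedhere
\]
\end{proof}

\section{\bf Proof of Theorem \ref{TA}}\label{upper}

\subsection{The construction of the graph}\label{constr}
Fix an integer $m\ge1$, and put
\begin{equation}\label{par}
D=1000m,\qquad U=mD,\qquad N=2^{40m}.
\end{equation}
Our index set is a disjoint union
\[
I=\{*\}\cup I_0\cup I_1\cup I_2,\qquad I_0=[D]\times[D],\quad|I_1|=D,\quad|I_2|=D^2 .
\]
The sets $\{b\}\times[D]$ are the \emph{rows} of $I_0$. Each row will carry a Riesz product, and $I_1$ and $I_2$ will carry the errors. For $Z\subset I$, write
\[
u=u(Z):=1+|Z\cap I_1|,\qquad w=w(Z):=|Z\cap I_0| .
\]
We say that $Z$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $*\notin Z$;
\item[(b)] every row contains either no points of $Z$ or exactly $u$ of them;
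\item[(c)] $|Z\cap I_2|=U-w$.
\end{itemize}

Let $\Gamma=\Z_N^I\times\Z_2^{I_1\cup I_2}$. An element $\gamma\in\Gamma$ has coordinates $\gamma_i\in\Z_N$ for $i\in I$, and $\sigma_i(\gamma)\in\Z_2$ for $i\in I_1\cup I_2$. Let $Z(\gamma)=\{i\in I:\gamma_i=0\}$, and
\[
\Sigma=\big\{\gamma\in\Gamma:\ Z(\gamma)\ \text{is admissible, and}\ \sigma_i(\gamma)=1\ \text{for all}\ i\in Z(\gamma)\cap(I_1\cup I_2)\big\}.
\]
This set is symmetric and does not contain $0$. Let $G_m$ be its Cayley graph. By (a), the coordinate $x\mapsto x_*$ is a proper coloring, so
\begin{equation}\label{apriori}
\vt(G_m)\le N\le e^{3D/4}.
\end{equation}

\subsection{An integral representation on $G_m$}
For $i\in I$, let $e_i$ be the kernel that equals $1$ on the edge $xy$ if $x_i=y_i$, and equals $0$ otherwise. Assigning to $x$ the basis vector of $\R^N$ with index $x_i$, we see that $e_i\in\cQ$. If $i\in I_1\cup I_2$, multiply this vector by $(-1)^{\sigma_i(x)}$. By the definition of $\Sigma$, the resulting kernel is $-e_i$. Thus
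\begin{equation}\label{rev}
e_i\in\cS,\qquad i\in I_1\cup I_2 .
\end{equation}
We regard $u$ and $w$ as kernels, evaluating them on the edge $xy$ at the set $Z(x-y)$. Then, by (c), \eqref{rev} and \eqref{ideal},
\begin{equation}\label{three}
\begin{gathered}
\frac w{D^2}=\frac1{D^2}\sum_{i\in I_0}e_i\in\cQ,\qquad\qquad
\frac{U-w}{D^2}=\frac1{D^2}\sum_{i\in I_2}e_i\in\cS,\\
\binom{u-1}{l}=\sum_{J\subset I_1,\ |J|=l}\ \prod_{i\in J}e_i\ \in\ \binom Dl\cS,\qquad l\ge1 .
\end{gathered}
\end{equation}

Let $X\in\cQ$ be arbitrary, and average the Riesz products of the rows:
\[
M:=\frac1D\sum_{b=1}^DR\big(e_{(b,1)}X,\dots,e_{(b,D)}X\big).
\]
By \eqref{apriori} and Lemma \ref{Lriesz}, $M\in3000\,\cC$. On a given edge, by (b), exactly $w/u$ rows contribute, and each of them contributes $\sum_{k\ \mathrm{odd}}\binom uk(X/D)^k$. Since $\binom uk=\frac uk\binom{u-1}{k-1}$,
\[
M=\frac w{D^2}\,X+M',\qquad
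M':=\frac w{D^2}\sum_{k=3,5,\dots}\binom{u-1}{k-1}\frac{X^k}{kD^{k-1}} .
\]
By \eqref{three} and \eqref{ideal}, the term of $M'$ with index $k$ is in $\frac1{k!}\cS$. Hence $M'\in\cS$. Therefore
\begin{equation}\label{main}
\frac X{1000}=\frac U{D^2}\,X=M-M'+\frac{U-w}{D^2}\,X\ \in\ 3000\,\cC+2\,\cS .
\end{equation}
By Lemma \ref{Lalt} and Proposition \ref{P0},
\begin{equation}\label{Kbound}
K(G_m)\le1000\cdot3008 .
\end{equation}

\subsection{The theta function is large}\label{large}
Let $u$ and $a$ be integers such that
\begin{equation}\label{range}
1\le u\le3m,\qquad0\le a\le D,\qquad au\le U .
\end{equation}
Choose a random admissible set $Z$ by selecting $a$ rows, $u$ points in each of these rows, $u-1$ points in $I_1$, and $U-au$ points in $I_2$, all uniformly and independently. Then choose $\gamma$ uniformly among the elements of $\Sigma$ with $Z(\gamma)=Z$. The law $\mu_{u,a}$ of $\gamma$ is a symmetric probability measure on $\Sigma$.

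\medskip\noindent
\emph{The transform of $\mu_{u,a}$.} Let $\xi$ be a character of $\Gamma$, and let $F$ be the set of those $i\in I$ for which $\xi$ depends on $\gamma_i$ or on $\sigma_i$. Given $Z$, the coordinates $\gamma_i$ with $i\notin Z$ are independent and uniform on $\Z_N\setminus\{0\}$. Making them uniform on $\Z_N$ changes the expectation of $\xi$ by at most $2|I|/N$. After this change, the conditional expectation of $\xi$ is $0$ unless $F\subset Z$. If $F\subset Z$, it is a sign $\kappa_\xi$, namely $-1$ raised to the number of coordinates $\sigma_i$ on which $\xi$ depends. Thus
\begin{equation}\label{ft}
\big|\widehat{\mu_{u,a}}(\xi)-\kappa_\xi\,\mathbb P(F\subset Z)\big|\le\frac{2|I|}N,
\qquad\text{and}\quad\kappa_\xi=1\ \ \text{if}\ F\subset I_0 .
\end{equation}

If $*\in F$, the probability in \eqref{ft} is zero, and we put $p_F=0$. Otherwise, suppose that $F$ meets exactly $l$ rows, in $k_1,\dots,k_l\ge1$ points respectively, and that $|F\cap I_1|=t_1$ and $|F\cap I_2|=t_2$. Write $(x)_k=x(x-1)\cdots(x-k+1)$. Then
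\begin{equation}\label{prob}
\mathbb P(F\subset Z)=\frac{(a)_l}{(D)_l}\ \prod_{j=1}^l\frac{(u)_{k_j}}{(D)_{k_j}}\cdot
\frac{(u-1)_{t_1}}{(D)_{t_1}}\cdot\frac{(U-au)_{t_2}}{(D^2)_{t_2}} .
\end{equation}
Take one factor $u$ from each $(u)_{k_j}$ and combine these with $(a)_l$. We obtain $\mathbb P(F\subset Z)=p_F(u,au)$, where
\[
p_F(u,w):=\frac{\prod_{j=0}^{l-1}(w-ju)}{(D)_l}\ \prod_{j=1}^l\frac{(u-1)_{k_j-1}}{(D)_{k_j}}\cdot
\frac{(u-1)_{t_1}}{(D)_{t_1}}\cdot\frac{(U-w)_{t_2}}{(D^2)_{t_2}}
\]
is a polynomial of degree at most $|F|$. Since $l\le D\le U$,
\begin{equation}\label{pos}
p_F(1,U)\ge0\ \ \text{for all}\ F,\qquad\text{and}\qquad p_F(1,U)=0\ \ \text{unless}\ F\subset I_0 .
\end{equation}
Also, $u/D$ and $U/D^2$ are both less than $1/256$. So \eqref{prob} gives
\begin{equation}\label{tail}
\mathbb P(F\subset Z)\le256^{-|F|} .
\end{equation}

\medskip\noindent
\emph{Extrapolation to the point $(1,U)$.} We use the pairs
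\[
u\in\{m+1,\dots,2m+1\},\qquad a\in\big\{\lfloor U/u\rfloor-m,\dots,\lfloor U/u\rfloor\big\}.
\]
They satisfy \eqref{range}, because $D/3\le U/u\le D$. Let $p(u,w)$ be a polynomial of degree at most $m$. For each $u$, Lemma \ref{Lext} extrapolates $a\mapsto p(u,au)$ to $a=U/u$, which gives $p(u,U)$. A second application extrapolates $u\mapsto p(u,U)$ to $u=1$. We obtain real numbers $\lambda_{u,a}$, independent of $p$, such that
\begin{equation}\label{quad}
\sum_{u,a}\lambda_{u,a}\,p(u,au)=p(1,U),\qquad\sum_{u,a}|\lambda_{u,a}|\le64^m .
\end{equation}
Define
\[
W=\sum_{u,a}\lambda_{u,a}\,\mu_{u,a}.
\]
This is a symmetric real measure on $\Sigma$. Taking $p=1$ in \eqref{quad}, we see that its total mass is $1$. By \eqref{ft}, $\widehat W(\xi)$ differs from
\begin{equation}\label{ideal2}
\kappa_\xi\sum_{u,a}\lambda_{u,a}\,p_F(u,au)
\end{equation}
by at most $64^m\cdot6D^2/N\le4^{-m}$. If $|F|\le m$, then \eqref{ideal2} equals $\kappa_\xi\,p_F(1,U)$, which is nonnegative by \eqref{ft} and \eqref{pos}. If $|F|>m$, then by \eqref{tail} its absolute value is at most $64^m256^{-m}=4^{-m}$. In both cases $\widehat W(\xi)\ge-2\cdot4^{-m}\ge-2^{-m}$. By Lemma \ref{Lcay},
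\begin{equation}\label{thetabound}
\vt(G_m)>2^m .
\end{equation}

Finally, $\log|\Gamma|\le|I|\log(2N)\le C_0m^3$ for an absolute constant $C_0$. Given a large $n$, take the largest $m$ with $C_0m^3\le\log n$, and add isolated vertices to $G_m$. This changes neither $K$ nor $\vt$, and Theorem \ref{TA} follows from \eqref{Kbound} and \eqref{thetabound}. \qed

\begin{remark}
The point $(u,w)=(1,U)$ would describe an edge on which $U$ different rows have one agreement each. On such an edge the Riesz products would make no error, and the reversible kernels in \eqref{rev} would vanish. No such edge exists, since there are only $D$ rows. The measure $W$ imitates one on all characters of order at most $m$, and this is enough to make $\vt$ large.
\end{remark}

\section{\bf Proof of Theorem \ref{TB}}\label{lower}

\subsection{A more general statement}
We use the dual description of the vector chromatic number \cite{Sch}, \cite{GRSS}: $\cv(G)$ is the maximum of $\sum_{x,y}B_{xy}/\operatorname{tr}B$ over the nonzero positive semidefinite matrices $B$ that have nonnegative entries and vanish at all pairs of distinct non-adjacent vertices.

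\begin{proposition}\label{Plow}
Let $B$ be a positive semidefinite $V\times V$ matrix with nonnegative entries whose sum is $1$. Let $A$ be a real symmetric matrix with $A_{xy}=0$ unless $xy\in E$. Suppose that, for some $0<\epsilon\le\frac12$ and some probability vector $\pi$ on $V$,
\begin{equation}\label{close}
\Big|\sum_{x,y}(B_{xy}-A_{xy})\,t_xt_y\Big|\le\epsilon\sum_x\pi_xt_x^2,\qquad t\in\R^V .
\end{equation}
Then $K(G)\ge c\sqrt{\log(1/\epsilon)}$.
\end{proposition}

\noindent
To deduce Theorem \ref{TB}, take an optimal $B$ in the dual description, normalized so that its entries have sum $1$. Let $A$ be its off-diagonal part, $\epsilon=\operatorname{tr}B=1/\cv(G)$, and $\pi_x=B_{xx}/\epsilon$.

We now prove the proposition. Put
\[
K=K(G),\qquad d=\lfloor256K^2\rfloor+1 .
\]
Write $B_{xy}=\langle b_x,b_y\rangle$ with $b_x\in\R^V$. Applying \eqref{close} to basis vectors and to the constant vector, we obtain
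\begin{equation}\label{trace}
\sum_x\|b_x\|^2\le\epsilon,\qquad\sum_{x,y}A_{xy}\ge\tfrac12 .
\end{equation}

Let $z$ be a standard Gaussian vector in $\R^d$. Let $H_\alpha$ be the orthonormal Hermite polynomials on $\R^d$, indexed by multi-indices $\alpha$. Define
\[
r(z)=\sqrt{K/d}\ \|z\|,\qquad\psi(z)=\big(2^{-|\alpha|/2}H_\alpha(z)\big)_\alpha\in\ell^2 .
\]
In one variable, $\E\,z^2H_k(z)^2=2k+1$. Since $\sum_k2^{-k}=2$ and $\sum_k(2k+1)2^{-k}=6$,
\begin{equation}\label{eta}
\eta^2:=\epsilon\,\E\,r(z)^2\|\psi(z)\|^2=3K2^d\epsilon .
\end{equation}
We work in the Hilbert space $\R^V\otimes\ell^2$. For an element $Y$ of this space, $Y'$ denotes its component in the coordinates with $|\alpha|=1$, and $Y''=Y-Y'$.

\subsection{A convex set}
Let $\cZ$ be the closure of the convex set of all vectors
\begin{equation}\label{zon}
\sum_xb_x\otimes\E\big[h_x(z)\psi(z)\big],
\end{equation}
where the $h_x$ are measurable real functions on $\R^d$ with $|h_x|\le r$. In this set, a large linear component forces a nonlinear one.

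\begin{lemma}\label{Lzon}
Every $Y\in\cZ$ satisfies
\[
2\sqrt{d/K}\ \|Y'\|^2\le\sqrt{2K}+e^d\,\|Y''\| .
\]
\end{lemma}

\begin{proof}
We may assume that $Y$ is given by \eqref{zon}. Let $g_x=\E[h_x(z)z]\in\R^d$. By Bessel's inequality $\|g_x\|^2\le\E\,r^2=K$. So $q_x:=\sqrt{d/K}\,g_x$ satisfies $\|q_x\|^2\le d$. For $q\in\R^d$, put
\[
\tau(q)=\big(2^{|\alpha|/2}q^\alpha/\sqrt{\alpha!}\big)_\alpha,\qquad\text{so that}\quad\|\tau(q)\|^2=e^{2\|q\|^2}.
\]
The generating function of the Hermite polynomials gives
\[
\big\langle\E[h_y\psi],\tau(q_x)\big\rangle=\E\,h_y(z)e^{\langle q_x,z\rangle-\|q_x\|^2/2}
=\E\,h_y(z+q_x)\le\E\,r(z+q_x)\le\sqrt{2K}.
\]
Let $T=\sum_xb_x\otimes\tau(q_x)$. The entries of $B$ are nonnegative and have sum $1$. Hence
\[
\langle Y,T\rangle\le\sqrt{2K},\qquad\|T\|\le e^d .
\]
On the other hand, $\|Y'\|^2=\frac12\sum_{x,y}B_{xy}\langle g_x,g_y\rangle$, and so
\[
\langle Y',T\rangle=\sum_{x,y}B_{xy}\langle g_y,q_x\rangle=2\sqrt{d/K}\ \|Y'\|^2 .
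\]
Now use $\langle Y',T\rangle\le\langle Y,T\rangle+\|Y''\|\,\|T\|$.
\end{proof}

\subsection{A random vector}
Let $z_x$, $x\in V$, be independent copies of $z$. Apply Proposition \ref{P0} to the unit vectors $z_x/\|z_x\|$. We obtain random signs $s_x$, whose conditional law depends on $(z_x)_{x\in V}$, such that $f_x:=r(z_x)s_x$ satisfy
\begin{equation}\label{rep}
\E\big[f_xf_y\,\big|\,(z_v)_{v\in V}\big]=\langle z_x,z_y\rangle/d,\qquad xy\in E .
\end{equation}
(For a measurable choice, take among the suitable laws on $\{-1,1\}^V$ the one of least Euclidean norm.) Define
\[
Y=\sum_xb_x\otimes f_x\psi(z_x).
\]
By \eqref{rep}, for $xy\in E$ the expectation of $f_xf_yH_\alpha(z_x)H_\alpha(z_y)$ is $1/d$ if $|\alpha|=1$, and is $0$ otherwise. Expand $\E\|Y'\|^2$ and $\E\|Y''\|^2$ as quadratic forms with matrix $B$. By \eqref{close} and \eqref{eta}, replacing $B$ by $A$ changes each of them by at most $\eta^2$. After the replacement they equal $\frac12\sum_{x,y}A_{xy}$ and $0$, respectively. Therefore, by \eqref{trace},
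\begin{equation}\label{parts}
\|Y'\|_{L^2}\ge\tfrac12-\eta,\qquad\|Y''\|_{L^2}\le\eta .
\end{equation}

Although each $f_x$ may depend on all the $z_v$, the vector $Y$ is close to $\cZ$.

\begin{lemma}\label{Ldist}
$\|\operatorname{dist}(Y,\cZ)\|_{L^2}\le4\eta$.
\end{lemma}

\begin{proof}
The vectors $\zeta_x=b_x\otimes r(z_x)\psi(z_x)$ are independent, and $Y=\sum_xs_x\zeta_x$. The support function of $\cZ$ at a vector $\phi$ is $\sum_x\E|\langle\phi,\zeta_x\rangle|$. Hence
\[
\operatorname{dist}(Y,\cZ)\le\sup_{\|\phi\|\le1}\ \sum_x\big(|\langle\phi,\zeta_x\rangle|-\E|\langle\phi,\zeta_x\rangle|\big).
\]
Let $\varepsilon_x$ be new independent uniform signs. By symmetrization \cite[Lemma 6.3]{LT}, the $L^2$-norm of the right side is at most
\[
2\,\Big\|\sup_{\|\phi\|\le1}\Big|\sum_x\varepsilon_x|\langle\phi,\zeta_x\rangle|\Big|\,\Big\|_{L^2}.
\]
The contraction principle \cite[Theorem 4.12]{LT} says that applying a $1$-Lipschitz function that vanishes at $0$ to each coefficient increases the $L^2$-norm of such a supremum by a factor of at most $2$. Applied to the absolute value, it bounds the last expression by
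\[
4\,\Big\|\sum_x\varepsilon_x\zeta_x\Big\|_{L^2}=4\Big(\sum_x\|b_x\|^2\ \E\,r^2\|\psi\|^2\Big)^{1/2}\le4\eta,
\]
where we used \eqref{trace} and \eqref{eta}.
\end{proof}

\subsection{Conclusion}
Let $\widetilde Y$ be the point of $\cZ$ nearest to $Y$. By \eqref{parts} and Lemma \ref{Ldist},
\[
\|\widetilde Y'\|_{L^2}\ge\tfrac12-5\eta,\qquad\|\widetilde Y''\|_{L^2}\le5\eta .
\]
Suppose $\eta\le e^{-d}/20$. Applying Lemma \ref{Lzon} to $\widetilde Y$ and taking expectations, we obtain
\[
\tfrac18\sqrt{d/K}\le\sqrt{2K}+\tfrac14\le2\sqrt K .
\]
That is, $d\le256K^2$, contrary to the choice of $d$. So $\eta>e^{-d}/20$, and by \eqref{eta},
\[
1/\epsilon\le1200K(2e^2)^d\le e^{CK^2}.
\]
This proves Proposition \ref{Plow}, and with it Theorem \ref{TB}. \qed

\section{\bf Two variations}\label{var}

\subsection{Proof of Theorem \ref{TC}}
Here the errors of the Riesz products cancel exactly, at the price of a small linear term. Let $d=q^2\ge144$. For $z\in\{-1,1\}^d$ and $J\subset[d]$, write $z^J=\prod_{j\in J}z_j$. Form a list in which every $z\in\{-1,1\}^d$ appears exactly
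\[
(q+z_1+\dots+z_d)^2
\]
times. These multiplicities are even, because $q$ and $d$ have the same parity. The list has length $L=2d\,2^d$. The law $\nu$ of a random entry has density
\[
1+\frac1q\sum_jz_j+\frac1d\sum_{j<k}z_jz_k
\]
with respect to the uniform measure. Thus $\hat\nu(J):=\int z^Jd\nu$ is given by
\begin{equation}\label{nu}
\hat\nu(J)=1,\ \ \frac1q,\ \ \frac1d\quad\text{for}\ |J|=0,1,2,\qquad\qquad\hat\nu(J)=0\quad\text{for}\ |J|\ge3 .
\end{equation}
Let $\Gamma=(\{-1,1\}^d)^L$, let $\Sigma\subset\Gamma$ consist of all rearrangements of the list, and let $G$ be the Cayley graph of $\Sigma$. Translations and permutations of the $L$ factors act transitively on the edges.

\medskip\noindent
\emph{The upper bounds.} Fix $J$ with $|J|=3$, and assign to $x=(x_1,\dots,x_L)$ the unit vector $\binom L2^{-1/2}(x_b^Jx_{b'}^J)_{b<b'}$. For $\gamma\in\Sigma$ we have $\sum_b\gamma_b^J=0$. So the inner product on every edge is $-1/(L-1)$, and
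\[
\vt(G)\le L\le e^{3d/4}.
\]
Let $e_{bj}\in\cQ$ be the kernel $(x_b)_j(y_b)_j$. For $X\in\cQ$, by \eqref{nu},
\[
\frac1L\sum_{b=1}^LR(e_{b1}X,\dots,e_{bd}X)=\sum_{|J|\ \mathrm{odd}}\hat\nu(J)\,(X/d)^{|J|}=\frac Xq .
\]
By Lemma \ref{Lriesz}, $K(G)\le3000q$.

\medskip\noindent
\emph{The lower bound.} Let $\gamma$ be uniform on $\Sigma$. By Lemma \ref{Lcay}, it suffices to show that for all $J_1,\dots,J_L\subset[d]$,
\begin{equation}\label{eig}
\lambda:=\E\prod_b\gamma_b^{J_b}\ \ge\ -\frac{32d^2}L=-\frac{16d}{2^d}.
\end{equation}
Any $4d$ or fewer entries of $\gamma$ are draws from the list without replacement. They can be coupled with independent samples from $\nu$, so that the two disagree with probability at most $16d^2/L$.

The multiplicities are even, so replacing every $J_b$ by its symmetric difference with one fixed set does not change $\lambda$. We may therefore assume that $\emptyset$ is a most frequent value of $J_b$. Let $l$ be the number of nonempty $J_b$. If $l\le4d$, the coupling gives $\lambda\ge\prod_b\hat\nu(J_b)-32d^2/L$, and \eqref{eig} follows from \eqref{nu}.

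Suppose $l>4d$. Take a maximal family of disjoint pairs $\{b,b'\}$ with $J_b\ne J_{b'}$. The unpaired indices all have the same $J_b$, so there are at most $L-l$ of them. Hence there are at least $2d$ pairs, and we keep exactly $2d$. Exchanging $\gamma_b$ and $\gamma_{b'}$ preserves the law of $\gamma$, and multiplies the product in \eqref{eig} by the sign $(\gamma_b\gamma_{b'})^{J_b\triangle J_{b'}}$. Averaging over these exchanges, we see that $|\lambda|$ is at most the probability that all $2d$ signs equal $1$. For independent samples the signs are independent, and by \eqref{nu} each equals $1$ with probability at most $(1+1/d)/2$. Therefore
\[
|\lambda|\le e^24^{-d}+16d^2/L\le32d^2/L . \qed
\]

\subsection{A bounded vector chromatic number is not enough}

\begin{proposition}\label{PD}
There are graphs $G'_m$ with $\cv(G'_m)\le1001$ and $K(G'_m)\ge c\sqrt m$.
\end{proposition}

\begin{proof}
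Take $D$ and $N$ from \eqref{par}, and keep only the coordinates in $I_1$. That is, let $\Gamma=\Z_N^D\times\Z_2^D$, and let $G'_m$ be the Cayley graph of
\[
\Sigma=\big\{\gamma:\ m\le|Z(\gamma)|\le2m,\ \text{and}\ \sigma_i(\gamma)=1\ \text{for all}\ i\in Z(\gamma)\big\}.
\]
As in \eqref{rev}, the kernel $-\frac1D\sum_ie_i$ is in $\cQ$. It is at most $-1/1000$, so $\cv(G_m')\le1001$.

For $m\le t\le2m$, let $\mu_t$ be the uniform measure on $\{\gamma\in\Sigma:|Z(\gamma)|=t\}$. The estimate \eqref{ft} holds for $\mu_t$, with $D$ in place of $|I|$, and with
\[
\mathbb P(F\subset Z)=(t)_{|F|}/(D)_{|F|}\le256^{-|F|}.
\]
For $F\ne\emptyset$, this is a polynomial in $t$ of degree $|F|$ that vanishes at $0$. Let $W=\sum_t\lambda_t\mu_t$, where the $\lambda_t$ are the coefficients of Lemma \ref{Lext} for extrapolation to $t=0$. Then $W$ has total mass $1$, and for every nontrivial character $\xi$,
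\[
|\widehat W(\xi)|\le8^m\big(256^{-m}+2D/N\big)\le2^{-m}.
\]
Hence \eqref{close} holds with $A_{xy}=W(x-y)/|\Gamma|$, $B_{xy}=|\Gamma|^{-2}$, $\pi_x=1/|\Gamma|$ and $\epsilon=2^{-m}$. Apply Proposition \ref{Plow}.
\end{proof}

\section{\bf Remaining questions}

\subsection{The size of the gap}
We do not know whether the exponent $1/3$ in Theorem \ref{TA} is best possible. It comes from using about $m^2$ coordinates, each with about $m$ bits.

\begin{problem}
How large can $\vt(G)$ be if $G$ has $n$ vertices and $K(G)$ is bounded? Can it be a power of $n$?
\end{problem}

\subsection{The order of $K(G)$}
By \eqref{ammn} and Theorem \ref{TB},
\[
c\max\big\{\log\omega(G),\sqrt{\log\cv(G)}\big\}\ \le\ K(G)\ \le\ C\log\vt(G).
\]
By Proposition \ref{PD} and Theorem \ref{TA}, neither side determines whether $K$ is bounded on a family of graphs. We have not found a parameter that does.

\begin{problem}
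Is there a graph parameter, computable in polynomial time, that is equivalent to $K(G)$ up to absolute constants?
\end{problem}

\end{document}
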